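\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\area}{\operatorname{area}}

\title[Systolic inequalities without symmetry]{Asymptotically sharp systolic inequalities for $2$-orbifolds without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every Riemannian metric of area $A$ on a spindle orbifold $S^2(m,n)$ and every $k\le (m+n)/2$, the $k$-th shortest closed geodesic has squared length at most $(\pi k+C)A$. The constant $C$ is universal, and Besse metrics show that the coefficient $\pi$ is optimal. On complete planes and cylinders of finite area the same bound holds for all $k$. We also extend Croke's systolic inequality to all closed $2$-orbifolds, and we prove the Calabi--Croke conjecture for spheres with a sufficiently large finite group of isometries.
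\end{abstract}
\maketitle

\section{Introduction}

A systolic inequality bounds lengths of closed geodesics in terms of the area, with no hypothesis on the curvature. For a Riemannian surface or $2$-orbifold $M$, let $\tau_k(M)$ be the infimum of all $T$ such that $M$ has at least $k$ closed geodesics of length at most $T$. Iterates are counted separately and orientations are ignored. The $k$-th systolic ratio is
\[
 \rho_k(M)=\frac{\tau_k(M)^2}{\area(M)} .
\]
Croke \cite{Cr} proved that $\rho_1$ is bounded on Riemannian $2$-spheres, and Rotman \cite{Ro} lowered his bound to $32$. The Calabi--Croke conjecture says that the supremum is $2\sqrt3$, the value approached near a doubled equilateral triangle.

Sharp bounds are known in the presence of a circle action. Abbondandolo, Bramham, Hryniewicz and Salom\~ao \cite{ABHS} showed that $\rho_1\le\pi$ on spheres of revolution. Lange and Soethe \cite{LS} extended this to the spindle orbifolds $S^2(m,n)$, which are spheres with two cone points of orders $m$ and $n$. If $\alpha\in\{0,1\}$ is the parity of $m+n$, their Theorem C states that every rotationally symmetric metric satisfies
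\begin{equation}\label{eq:LS}
 \rho_{\frac{m+n}{2-\alpha}}\le \frac{2(m+n)\pi}{(2-\alpha)^2}.
\end{equation}
Equality holds exactly for Besse metrics, whose geodesics are all closed.

Much less is known without the symmetry. Every closed $2$-orbifold has infinitely many closed geodesics \cite{La}, and on orbifold spheres $\tau_1$ is at most four times the diameter \cite{Ch}. Whether even $\rho_1$ is bounded on a fixed spindle was left open in \cite[Section~3]{LS}. Our main result is that \eqref{eq:LS} holds for all metrics, up to an additive constant that does not depend on $m$ and $n$.

\begin{thmA}
There is a universal constant $C$ such that every Riemannian metric on every spindle orbifold $S^2(m,n)$ satisfies
\[
 \rho_k\le \pi k+C\quad\text{for } 1\le k\le \frac{m+n}2,
 \qquad\text{and}\qquad
 \rho_{\frac{m+n}{2-\alpha}}\le \frac{2(m+n)\pi}{(2-\alpha)^2}+C .
\]
\end{thmA}

By the equality case of \eqref{eq:LS}, the leading terms cannot be improved. The doubled triangle shows that one cannot take $C=0$.

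An end of finite area behaves like a cone point of infinite order, and then the restriction on $k$ disappears.

\begin{thmB}
There is a universal constant $C$ such that for every $k\ge1$
\[
 \pi k\le \sup_M\rho_k(M)\le \pi k+C ,
\]
where $M$ ranges over the complete Riemannian planes of finite area. The same holds for cylinders. In particular, after enlarging $C$, every such surface of area $A$ has at least $T^2/(\pi A)-C$ closed geodesics of length at most $T$, for every $T>0$.
\end{thmB}

Bangert \cite{Ba} proved that these surfaces have infinitely many closed geodesics. The shortest one was estimated by Croke \cite{Cr} and by Beach and Rotman \cite{BR}. Albach \cite{Al} proved quadratic growth on each fixed $2$-sphere, which is an asymptotic statement. The count in Theorem B is uniform in the metric and has the best possible leading coefficient.

For smooth spheres, we can replace the circle action in \cite{ABHS} by a finite group.

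\begin{thmC}
There is a universal constant $C$ such that every Riemannian $2$-sphere with a finite group of isometries $\Gamma$ satisfies
\[
 \rho_1\le \pi+\frac{C}{|\Gamma|}.
\]
In particular, the Calabi--Croke conjecture holds whenever $|\Gamma|\ge C/(2\sqrt3-\pi)$.
\end{thmC}

If $\Gamma$ contains an antipodal map, then $\rho_1\le\pi$ by Pu's inequality \cite{Pu}; see \cite{CT} for a recent symplectic application. Theorem C also covers groups of rotations.

Theorems A and B of \cite{LS} concern two further ratios, $\rho_{\mathrm{contr}}$ and $\rho_{\mathrm{contr},2}$. They are defined like $\rho_1$, using only closed geodesics whose lift to the unit tangent bundle is contractible, respectively of order at most two in the fundamental group. Applying Theorem C to the universal cover of $S^2(m,m)$ gives
\[
 \rho_{\mathrm{contr}}\le 4\pi m+4C,\qquad \rho_{\mathrm{contr},2}\le \pi m+C
\]
for all metrics on $S^2(m,m)$. The leading terms are again the Besse values. For $m\neq n$, our Theorem A shows that both ratios are bounded, but we do not determine their growth in $m$ and $n$.

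Finally, Croke's inequality holds uniformly on all $2$-orbifolds.

\begin{thmD}
There is a universal constant $C$ such that $\rho_1\le C$ on every closed Riemannian $2$-orbifold.
\end{thmD}

As in the work of Loewner and Pu, the missing isometric circle action is replaced by a conformal one. Averaging over it produces an analogue of the generating function of \cite{ABHS,LS}, whose minimum we estimate as in those papers. Its critical points no longer correspond to closed geodesics. Instead, we realize its minimum, up to an error, by sweepouts that wind several times around the poles. The error can be large only if the area estimate has enough slack to absorb it, or if the surface has a long leg, which produces many short geodesics. We make no attempt to estimate $C$.

Section \ref{sec:prelim} collects background material. In Section \ref{sec:count} we count the geodesics produced by sweepouts. Section \ref{sec:gen} introduces the generating function, Section \ref{sec:sweep} constructs the sweepouts, and Section \ref{sec:legs} treats long legs. The theorems are proved in Section \ref{sec:proofs}.

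\section{Preliminaries}\label{sec:prelim}

The letter $C$ denotes universal constants, which may change from line to line. We write $\ell(\gamma)$ for the length of a path and $\bar\gamma$ for its reverse.

\subsection{The loop space}
Let $M$ be an oriented Riemannian $2$-orbifold and let $\Lambda$ be its space of free orbifold loops of class $H^1$ \cite{GH}. We normalize the energy $E$ so that $E=\ell^2$ on loops of constant speed. A loop of energy zero is a point together with an element of its local group. The other critical points of $E$ are the closed geodesics. Each unoriented closed geodesic gives at most two critical circles.

If $M$ is compact, then $E$ satisfies the Palais--Smale condition and the usual deformation lemmas for its gradient flow hold \cite{GH,Kl}. Approximation by geodesic polygons turns a homotopy through loops of length less than $T$ into a path in $\{E<T^2\}$.

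\begin{lemma}\label{lem:local}
Every neighbourhood $U'$ of an isolated critical circle of energy $b>0$ contains a neighbourhood $U$ such that $U\cap\{E<b\}$ meets at most two components of $U'\cap\{E<b\}$.
\end{lemma}

\begin{proof}
Pulling back the metric by the normal exponential map, we may assume that the geodesic is the core of a Riemannian annulus. A neighbourhood of the critical circle is swept out by the time shifts of a normal disc. By the splitting lemma of Gromoll and Meyer \cite{GM}, this disc has coordinates in which
\[
 E=b+|z_+|^2-|z_-|^2+e(z_0),
\]
where $e(0)=0$ and $0$ is an isolated critical point of $e$. Given a nearby point with $E<b$, first move $z_+$ to $0$.

If the index is positive, push $z_-$ out to a fixed small sphere and then move $z_0$ to $0$. This sphere has at most two components. If the index is zero, then $\dim z_0\le1$, because the lowest periodic eigenvalue of the scalar Jacobi operator is simple. So $\{e<0\}$ has at most two components near $0$.
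\end{proof}

\subsection{Contracting discs}
We need the following result of Liokumovich, Nabutovsky and Rotman.

\begin{theorem}[\cite{LNR}]\label{thm:LNR}
Let $B$ be a Riemannian $2$-disc and $p\in\partial B$. Then $\partial B$ can be contracted in $B$ through loops based at $p$ of length at most
$2\ell(\partial B)+686\sqrt{\area(B)}+2\operatorname{diam}(B)$.
\end{theorem}

\subsection{Conformal coordinates}\label{sec:coord}
Until the end of Proposition \ref{prop:main}, $M$ has finite area $A$ and is one of the following:
\begin{enumerate}
\item[(i)] a spindle $S^2(m,n)$ with $m\ge n$ and $(m,n)\neq(1,1),(2,2)$;
\item[(ii)] a complete cylinder, for which we put $m=n=\infty$;
\item[(iii)] a complete plane, for which we put $m=\infty$ and $n=1$.
\end{enumerate}
We denote the poles of orders $m$ and $n$ by $p_-$ and $p_+$. A pole of infinite order is an end.

If $n=1$, the point $p_+$ has to be chosen. We take a point at maximal distance from the following set $K$. In case (i), $K=\{p_-\}$. In case (iii), $K$ is the closure of the complement of a compact disc that contains a metric ball of radius $R$. The large number $R$ is fixed in Section \ref{sec:proofs}.

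By uniformization, the complement of the poles is the cylinder $\R\times\R/\Z$ with a metric $h(t,\theta)^2(dt^2+d\theta^2)$, where $p_\pm$ corresponds to $t\to\pm\infty$. Indeed, an end of finite modulus and finite area would contain a divergent path of finite length. Let $P_t$ be the parallel at height $t$, oriented by increasing $\theta$, and let
\[
 r(t)=\ell(P_t)=\int_0^1h(t,\theta)\,d\theta .
\]
The function $r$ is smooth and positive, and $\int r^2\,dt\le A$ by the Cauchy--Schwarz inequality. In particular, $\liminf r=0$ at both ends.

\section{Counting closed geodesics}\label{sec:count}

\begin{prop}\label{prop:count}
Let $1\le l\le(m+n)/2$ and $T>0$. Suppose that for $1\le j\le l$ and all $t_-<t_+$ with $r(t_\pm)$ sufficiently small, the iterated parallels $P_{t_-}^j$ and $P_{t_+}^j$ are homotopic in the cylinder through loops of length less than $T$. Then $\tau_l\le T$.
\end{prop}

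\begin{proof}
We may assume that only finitely many closed geodesics have length at most $T$. It suffices to find $2l-1$ critical circles in $\{0<E<T^2\}$. In the first three steps $M$ is a spindle.

\emph{Step 1: admissible functions.}
Let $\widetilde\Lambda$ be the space of pairs $(\gamma,a)\in\Lambda\times\R$ such that the holonomy of $\gamma$ is the rotation by $2\pi a$. It is a covering space of $\Lambda$. Every loop has a class $[\gamma]$ in $\pi_1^{\mathrm{orb}}(M)=\Z_d$, where $d=\gcd(m,n)$.

Call a real function $f$ on $\{E<b\}\subset\widetilde\Lambda$ \emph{admissible} if it is locally constant and $f(\gamma,a+1)-f(\gamma,a)$ depends only on $[\gamma]$. These functions form a vector space $V_b$.

\emph{Step 2: each critical circle imposes at most one condition.}
Let $0<b<b'\le T^2$, with no critical value in $(b,b')$. We claim that the codimension of the image of the restriction $V_{b'}\to V_b$ is at most the number of critical circles in $\Lambda$ at level $b$.

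For each such circle choose $U\subset U'$ as in Lemma \ref{lem:local}. The holonomy is constant on the circle, so we can take the sets $U'$ disjoint and evenly covered. For $f\in V_b$, require that $f$ be constant on the part of one lift of $U$ where $E<b$. This is at most one linear condition per circle.

If these conditions hold, extend $f$ by a constant to the chosen lift of each $U$, and to the other lifts by the rule for $a\mapsto a+1$. For every $b''<b'$ and all large $s$, the negative gradient flow $\psi_s$ maps $\{E\le b''\}$ into the enlarged domain of $f$. Hence $\lim_{s\to\infty}f\circ\psi_s$ is an extension of $f$ in $V_{b'}$. This proves the claim.

Fix a small $\varepsilon>0$. Adding up codimensions, we see that it remains to show that the image of $V_{T^2}\to V_\varepsilon$ has codimension at least $2l-1$.

\emph{Step 3: independent conditions.}
The zero set of $E$ in $\widetilde\Lambda$ is
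\[
 (M\times\Z)\cup\big(\{p_-\}\times\tfrac1m\Z\big)\cup\big(\{p_+\}\times\tfrac1n\Z\big).
\]
For loops in the cylinder, the coordinate frame gives a continuous choice of $a$. With the appropriate orientation, its value on $P_t$ is $\frac1{2\pi}\int_0^1\partial_t\log h\,d\theta$. This tends to $1/m$ as $t\to-\infty$ and to $-1/n$ as $t\to\infty$. Our homotopies and their orientation reversals therefore join $(p_-,j/m)$ to $(p_+,-j/n)$ in $\{E<T^2\}$ for $0<|j|\le l$. For these $j$, the functionals
\[
 s_j(f)=f(p_-,j/m)-f(p_+,-j/n)
\]
on $V_\varepsilon$ vanish on the image of $V_{T^2}$.

Let $\xi_-,\xi_+,\kappa\colon\Z\to\R$ have periods $m,n,d$, respectively, with $\xi_\pm(0)=0$. Define $f(x,a)=\kappa(0)a$ on $M\times\Z$ and
\[
 f(p_-,j/m)=\xi_-(j)+\kappa(j)\frac jm,\qquad
 f(p_+,-j/n)=\xi_+(j)-\kappa(j)\frac jn .
\]
Both of these loops have class $j$ modulo $d$. So $f$ extends to a neighbourhood of $\{E=0\}$ and then, by the flow, to an element of $V_\varepsilon$. It satisfies
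\[
 s_j(f)=\xi_-(j)-\xi_+(j)+\Big(\frac1m+\frac1n\Big)j\kappa(j).
\]
The polynomial $(z^m-1)(z^n-1)$ has double roots at the $d$-th roots of unity, and its other roots are simple. Hence the right side runs through all solutions of the associated linear recurrence that vanish at $j=0$; compare the periodicity theorem of Fine and Wilf \cite{FW}. Any $m+n$ consecutive values of a solution can be prescribed. Since $2l\le m+n$, the $2l-1$ functionals $s_j$ with $-l<j\le l$ and $j\ne0$ are independent.

\emph{Step 4: planes and cylinders.}
As in \cite{Ba}, we first find locally convex neighbourhoods of the ends. Let $Q=\{t\le t_0\}$ be disjoint from the closed geodesics of length at most $T$. Choose $t_1<t_0$ such that $r(t_1)$ is smaller than $T$ and than the length of every essential loop in $Q$ that meets $\partial Q$.

Take a shortest essential loop in $Q$ among those that meet $\{t\ge t_1\}$. It misses $\partial Q$, so it is a simple geodesic loop. It is not a closed geodesic, so it lies in $\{t\le t_1\}$ and has its vertex on $P_{t_1}$. Its angle facing the end is thus at most $\pi$, and it bounds a locally convex neighbourhood $W_-$ of that end. For a cylinder, construct $W_+$ likewise, disjoint from $W_-$. For a plane put $W_+=\emptyset$.

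Let $\mathcal W\subset\Lambda$ be the set of loops in the interior of $W_-\cup W_+$. Now let $V_b$ be the space of locally constant functions on $\{E<b\}\cup\mathcal W\subset\Lambda$. For $b\le T^2$ these sets do not change if we make the metric cylindrical far inside $W_\pm$, and we do so.

Step 2 then applies with Birkhoff's curve shortening deformation \cite[Appendix]{Kl} in place of the gradient flow. Indeed, this deformation preserves $\mathcal W$ by local convexity, and the loops of $\{E<T^2\}\setminus\mathcal W$ lie in a fixed compact part of $M$. Only the critical circles outside $\mathcal W$ impose conditions.

For small $\varepsilon$ and $j\ne0$, the loops of $\mathcal W$ that lie in $W_-$ and have winding number $j$ form an open and closed subset of $\{E<\varepsilon\}\cup\mathcal W$. For $0<|j|\le l$, our homotopies join this subset to a loop in $W_+$, or to the constant loop $p_+$. This gives $2l$ independent conditions.
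\end{proof}

\section{The generating function}\label{sec:gen}

Fix an integer $k$ with $1\le k\le(m+n)/2$ and rescale the metric so that
\[
 \pi A=k .
\]
Our goal becomes $\tau_k\le k+C$. For $c\ge0$ and $1\le j\le k$ define
\[
 G(c)=2\int_\R\sqrt{(r^2-c^2)_+}\,dt,\qquad F_j(c)=jc+G(c).
\]
The function $G\colon[0,\infty)\to[0,\infty]$ is continuous, and it is finite for $c>0$. For a rotationally symmetric metric and $j=(m+n)/2$, the function $F_j$ corresponds to the generating function of \cite{LS}, with $c$ the value of the Clairaut integral.

Put $\delta=k-\min F_k$. The next lemma shows that this deficit controls the region where the parallels are long.

\begin{lemma}\label{lem:deficit}
We have $0\le\delta\le k$. If $\lambda>0$ and $\lambda^2\ge 4+2\delta$, then
\[
 \int_{\{r>\lambda\}}r\,dt\le\lambda
 \qquad\text{and}\qquad
 \area\big(\{r>\lambda\}\times\R/\Z\big)\le\lambda^2 .
\]
\end{lemma}

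\begin{proof}
Let $\mu=\min F_k$, $\Delta=A-\int r^2\,dt\ge0$ and $S=\int_{\{r\ge2\}}r^2\,dt$. By Fubini's theorem,
\[
 \int_0^\infty G\,dc=\frac\pi2\int r^2\,dt=\frac{k-\pi\Delta}{2}.
\]
Since $G(c)\ge(\mu-kc)_+$, we get $\mu^2/(2k)\le k/2$. Hence $\mu\le k$ and $\int_0^1G\,dc\ge\mu^2/(2k)$.

For $r\ge2$ we have
\[
 2\int_1^r\sqrt{r^2-c^2}\,dc\ge2r^2\int_{1/2}^1\sqrt{1-u^2}\,du\ge\frac{r^2}2,
\]
so $\int_1^\infty G\,dc\ge S/2$. Altogether,
\[
 S+\pi\Delta\le\frac{k^2-\mu^2}{k}\le2\delta\le\lambda^2 .
\]
The two quantities in the statement are at most $S/\lambda$ and $S+\Delta$, respectively.
\end{proof}

From now on $\lambda>0$ is a regular value of $r$ with
\begin{equation}\label{eq:lambda}
 4+2\delta\le\lambda^2\le5+2\delta\le 5+2k .
\end{equation}
Let $\mu_j$ be the minimum of $F_j$ on $[0,\lambda]$. The function $F_k$ attains its global minimum in $[0,1]$, and $G(\lambda)\le2\lambda$. Therefore
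\begin{equation}\label{eq:mu}
 \mu_1\le\dots\le\mu_k=k-\delta,\qquad \mu_1\le3\lambda .
\end{equation}

A \emph{thick band} is the closure of a component of $\{r>\lambda\}\times\R/\Z$. It is a compact annulus bounded by two parallels of length $\lambda$. The \emph{depth} $D\in[0,\infty]$ is the supremum of $d(z,\partial B)$ over all thick bands $B$ and all $z\in B$. If there are no thick bands, then $D=0$.

\section{Sweepouts from the generating function}\label{sec:sweep}

\begin{prop}\label{prop:sweep}
Suppose that $D<\infty$. Let $1\le j\le k$, and let $t_-<t_+$ satisfy $r(t_\pm)<1/(2k)$. Then $P_{t_-}^j$ and $P_{t_+}^j$ are homotopic in the cylinder through loops of length at most $\mu_j+C(\lambda+D)$.
\end{prop}

Our loops climb along one spiral, descend along another, and spend their remaining turns on a short parallel. As in \cite{Ba}, we move only boundedly many turns at a time.

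\begin{proof}
Let $c\in[0,\lambda]$ satisfy $F_j(c)=\mu_j$. If $c\ge\lambda-1/k$, put $c'=\lambda$. Otherwise let $c'$ be a regular value of $r$ in $[c+1/(2k),c+1/k]$. Where $r\le c'$ we use the loops $P_t^j$, of length at most $jc'\le\mu_j+1$. The set $\{r>c'\}$ has finitely many components in $[t_-,t_+]$. It remains to cross the closure $I$ of one of them. At both endpoints of $I$ we have $r=c'$.

\emph{Step 1: the slope.}
On $I$ put $\sigma=c/\sqrt{r^2-c^2}$ where $r<\lambda$, and $\sigma=0$ elsewhere. This function is bounded. Let $\phi$ be a primitive of $\sigma$. We claim that
\begin{equation}\label{eq:slope}
 2\int_I\sigma\,dt\le j,\qquad
 2\int_{I'}\big(r\sqrt{1+\sigma^2}-c\sigma\big)\,dt\le G(c)+2\lambda
\end{equation}
for every interval $I'\subset I$.

If $c=\lambda$, then $\sigma=0$. If $c<\lambda$, then $(G(c)-G(c+\varepsilon))/\varepsilon\le j$ for small $\varepsilon>0$, and Fatou's lemma gives the first inequality. The second integrand equals $\sqrt{r^2-c^2}$ where $r<\lambda$ and equals $r$ elsewhere. So the second inequality follows from Lemma \ref{lem:deficit}.

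Subdivide $I$ by points $t_0<\dots<t_N$ so that each band $B_i=[t_{i-1},t_i]\times\R/\Z$ is either thick or \emph{thin}. Here thin means that $r\le\lambda$ on $[t_{i-1},t_i]$ and
\[
 \int_{t_{i-1}}^{t_i}\sigma\,dt\le1,\qquad
 \max_{B_i}h\cdot\int_{t_{i-1}}^{t_i}\sqrt{1+\sigma^2}\,dt\le1 .
\]
In particular, $r(t_i)\le\lambda$ for all $i$.

\emph{Step 2: two spirals.}
For $u\in[0,1]$ let $e_i^\pm(u)$ be the arc $t\mapsto(t,u\pm\phi(t))$ across $B_i$. Its mean length with respect to $u$ is
\[
 J_i=\int_{t_{i-1}}^{t_i}r\sqrt{1+\sigma^2}\,dt\le\lambda .
\]
For each sign choose $(u_1^\pm,\dots,u_N^\pm)\in[0,1]^N$ minimizing the lower semicontinuous function
\[
 \sum_i\ell\big(e_i^\pm(u_i)\big)+\lambda\cdot\#\{i: u_i\ne u_{i+1}\}.
\]
Put $u_0^\pm=u_1^\pm$ and $x_i^\pm=(t_i,u_i^\pm\pm\phi(t_i))$. Let $\beta_i^\pm$ be the path from $x_{i-1}^\pm$ to $x_i^\pm$ that first moves horizontally by $u_i^\pm-u_{i-1}^\pm$ and then follows $e_i^\pm(u_i^\pm)$.

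Replacing $u_{i+1},\dots,u_l$ by a single value $u$ removes the jumps inside this block and creates at most two new ones. Minimality and averaging over $u$ therefore give
\begin{equation}\label{eq:spiral}
 \ell(\beta_{i+1}^\pm\cdots\beta_l^\pm)\le J_{i+1}+\dots+J_l+3\lambda
 \qquad(0\le i\le l\le N).
\end{equation}
The third $\lambda$ accounts for the initial horizontal piece. For the same reason, $\ell(e_i^\pm(u_i^\pm))\le3\lambda$.

\emph{Step 3: local moves.}
Call a path in $B_i$ \emph{elementary} if it consists of at most ten pieces, each of which is a horizontal segment in $\partial B_i$ of width at most $1$, or one of the two arcs $e_i^\pm(u_i^\pm)$ in either direction. We claim that if two elementary paths are homotopic in $B_i$ with fixed endpoints, then they are so through paths of length at most $C(\lambda+D)$.

If $B_i$ is thin, compress both paths linearly in $t$ onto $P_{t_{i-1}}$. Keep the endpoints fixed by adding vertical tails, which have length at most $1$. Every piece has length at most $\lambda$ throughout. On a circle, homotopic paths can be pulled tight to the same path without increasing their length.

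If $B_i$ is thick, the two arcs are vertical. They cut $B_i$ into one or two discs. These have perimeter at most $8\lambda$, area at most $\lambda^2$ and diameter at most $2D+4\lambda$. By Theorem \ref{thm:LNR}, applied after rounding the corners, a vertical side of such a disc can be pushed to the other three sides through paths of length at most $C(\lambda+D)$. In the universal cover of $B_i$, a universally bounded number of such pushes moves all vertical pieces of both paths to a single vertical segment. This segment and the two boundary lines form a tree, in which we pull the paths tight. This proves the claim.

\emph{Step 4: the loops.}
Let $\eta_i$ be the horizontal segment from $x_i^+$ to $x_i^-$ along which $\theta$ increases by a number in $[0,1)$. Let $\gamma_i$ be the parallel $P_{t_i}$ based at $x_i^+$. For $i\le l$ put
\[
 \omega_{i,l}=\beta_{i+1}^+\cdots\beta_l^+\;\eta_l\;\bar\beta_l^-\cdots\bar\beta_{i+1}^-\;\bar\eta_i .
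\]
Its winding number $w_{i,l}$ differs by at most $3$ from $\Theta_{i,l}=2(\phi(t_l)-\phi(t_i))$, and $\Theta_{i,l}\le j$ by \eqref{eq:slope}. Moreover, $w_{i,l}=w_{i,i+1}+\dots+w_{l-1,l}$ and $|w_{i-1,i}|\le5$.

Let $L_i$ be $\omega_{0,i}$ with $\gamma_0^{\,j-w_{0,i}}$ inserted at $x_0^+$. Let $L_i'$ be $\omega_{i,N}$ with $\gamma_N^{\,j-w_{i,N}}$ inserted at $x_N^+$. All these loops have winding number $j$. By \eqref{eq:slope} and \eqref{eq:spiral}, a loop built in this way from $\omega_{i,l}$ has length at most
\begin{align*}
 2\int_{t_i}^{t_l}r\sqrt{1+\sigma^2}\,dt+8\lambda+c'(j-\Theta_{i,l}+3)
 &\le G(c)+jc+13\lambda+j(c'-c)\\
 &\le\mu_j+14\lambda .
\end{align*}

\emph{Step 5: the homotopy.}
Up to backtracking, $L_0=\gamma_0^j$ and $L_N'=\gamma_N^j$. We join the loops in the order $L_0,\dots,L_N,L_0',\dots,L_N'$. By Step 3, up to five turns can be slid along the rising spiral, one band at a time, using the moves $\gamma_{l-1}^w\beta_l^+\simeq\beta_l^+\gamma_l^w$. Write $w=w_{i-1,i}$.
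\begin{itemize}
\item From $L_{i-1}$ to $L_i$: split off $\gamma_0^w$, slide it up to $x_{i-1}^+$, and replace $\gamma_{i-1}^w\eta_{i-1}$ by $\beta_i^+\eta_i\bar\beta_i^-$.
\item From $L_N$ to $L_0'$: slide the remaining turns from $x_0^+$ to $x_N^+$ one by one. Note that $\ell(\gamma_0)=\ell(\gamma_N)$.
\item From $L_{i-1}'$ to $L_i'$: replace $\bar\beta_i^-\bar\eta_{i-1}\beta_i^+$ by $\bar\eta_i\gamma_i^w$, and slide $\gamma_i^w$ up to $x_N^+$.
\end{itemize}
Splitting off or cancelling at most five turns, and carrying them, adds at most $C\lambda$ to the length. Every other operation is a move from Step 3, and only one such move takes place at a time. Hence all lengths are at most $\mu_j+C(\lambda+D)$.
\end{proof}

\section{Long legs}\label{sec:legs}

If $D$ is large, then $M$ has a long leg in addition to its two poles. Croke \cite{Cr} used three legs to find one short closed geodesic. We need many.

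\begin{prop}\label{prop:legs}
Let $q\ge1$ be an integer with $D>40\lambda q$. If $M$ is a plane, suppose also that $R\ge40\lambda q$. Then $M$ has at least $2^{q-1}$ prime closed geodesics of length at most $35\lambda q$. If $M$ is a spindle, it also has a closed geodesic of length at most $8\lambda$ that is trivial in $\pi_1^{\mathrm{orb}}(M)$.
\end{prop}

\begin{proof}
Choose a thick band $B$ and $z\in B$ with $d(z,\partial B)>40\lambda q$. By Lemma \ref{lem:deficit} and averaging, some vertical segment across $B$ has length at most $\lambda$. Its union with $\partial B$ is a graph $X$ of diameter at most $2\lambda$, and $d(z,X)\ge40\lambda q-\lambda$.

Put $Z=\{z\}$ if $n\ge2$, and $Z=\{z,p_+\}$ if $n=1$. We claim that
\begin{equation}\label{eq:far}
 d(Z,X)\ge40\lambda q-3\lambda>35\lambda q .
\end{equation}
Only the point $p_+$ for $n=1$ needs attention. If $X$ misses the set $K$ of Section \ref{sec:coord}, then $X$ separates $z$ from $K$. The choice of $p_+$ then gives
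\[
 d(K,X)+d(X,z)\le d(K,z)\le d(K,p_+)\le d(K,X)+2\lambda+d(X,p_+).
\]
If $X$ meets $K$, then $M$ is a plane and $d(X,p_+)\ge R-2\lambda$. This proves \eqref{eq:far}.

Base the lower and upper parallels of $X$ at the bottom of the vertical segment. We obtain loops $x$ and $y$ of lengths at most $\lambda$ and $3\lambda$. They generate the two factors of
\[
 \pi_1^{\mathrm{orb}}(M\setminus Z)=\Z_m*\Z_{n'} ,
\]
where $n'=n$ if $n\ge2$, $n'=\infty$ if $n=1$, and $\Z_\infty=\Z$. A loop in $M\setminus Z$ that misses $X$ is conjugate to a power of $x$, $y$ or $xy^{-1}$. Call all other conjugacy classes \emph{non-peripheral}.

Suppose that a non-peripheral class contains a loop of length at most $35\lambda q$. All such loops meet $X$, so by \eqref{eq:far} they stay in a compact subset of $M\setminus Z$. Hence the class has a shortest representative, which is a closed geodesic of $M$. It is prime if the class is not a proper power.

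Put $u=xy$. Put $v=x^2y$ if $m\ge3$. If $m=2$, then $n=1$, and we put $v=xy^2$. Consider the $2^q$ elements
\[
 u^{q+1}\,v\,W\,v ,
\]
where $W$ is a positive word of length $q$ in $u$ and $v$. They are cyclically reduced in the free product, and the block $u^{q+1}$ occurs exactly once in each cyclic word. By the normal form theorem for free products, they are pairwise non-conjugate, are not proper powers, and are non-peripheral. Their lengths are at most $7\lambda(2q+3)\le35\lambda q$. An unoriented geodesic represents at most two classes, so the first assertion follows.

For the second assertion use $xyx^{-1}y^{-1}$, which has length at most $8\lambda$. It is non-peripheral because $x$ and $y$ do not both have order two. It is trivial in the abelian group $\pi_1^{\mathrm{orb}}(M)$.
\end{proof}

\section{Proof of the systolic inequalities}\label{sec:proofs}

\begin{prop}\label{prop:main}
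Let $M$ be as in Section \ref{sec:coord}, let $1\le k\le(m+n)/2$ and let $\pi A=k$. Then $\tau_k+\tau_1\le k+C$.
\end{prop}

\begin{proof}
Let $q$ be the least positive integer with $2^q\ge140\lambda q$. Since $\lambda\ge2$, we have $q\le C\log\lambda$. By \eqref{eq:lambda}, the number $40\lambda q$ is bounded in terms of $k$ alone. So for a plane we can fix $R$ above this bound before choosing coordinates.

If $D>40\lambda q$, we iterate the geodesics of Proposition \ref{prop:legs} and obtain
\[
 \tau_k+\tau_1\le35\lambda q\big(\lceil 2^{1-q}k\rceil+1\big)\le\frac k2+C\lambda\log\lambda .
\]
This is at most $k+C$, because $\lambda^2\le5+2k$.

If $D\le40\lambda q$, Propositions \ref{prop:count} and \ref{prop:sweep} give $\tau_l\le\mu_l+C\lambda\log\lambda$ for $1\le l\le k$. By \eqref{eq:lambda} and \eqref{eq:mu},
\[
 \tau_k+\tau_1\le k-\delta+C\lambda\log\lambda
 \le k+\frac52-\frac{\lambda^2}2+C\lambda\log\lambda\le k+C. \qedhere
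\]
\end{proof}

\begin{proof}[Proof of Theorem A]
For $S^2(1,1)$ and $S^2(2,2)$ we have $k\le2$. The claim then follows from $\tau_2\le2\tau_1$ and Croke's inequality on the universal cover. In all other cases Proposition \ref{prop:main} gives the scale invariant estimate
\begin{equation}\label{eq:final}
 \frac{(\tau_k+\tau_1)^2}{A}\le\frac{\pi(k+C)^2}{k}\le\pi k+C' ,
\end{equation}
with $C'$ universal. This proves the first inequality, and the second one when $m+n$ is even.

Let $m+n=2k+1$. The number of closed geodesics of length at most $T$ is $\sum\lfloor T/\ell(\gamma)\rfloor$, summed over the prime ones. Replacing $T$ by $2T+\ell(\gamma_0)$, for a prime geodesic $\gamma_0$, at least doubles every term and adds one more to the term of $\gamma_0$. Hence $\tau_{2k+1}\le2\tau_k+\tau_1$, and \eqref{eq:final} gives $\rho_{m+n}\le4\pi k+4C'\le2\pi(m+n)+4C'$.
\end{proof}

\begin{proof}[Proof of Theorem B]
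The upper bound is \eqref{eq:final}. The counting statement follows by taking the largest $k$ with $(\pi k+C')A<T^2$.

For the lower bound, take a rotationally symmetric Besse metric on $S^2(2k-1,1)$ or $S^2(k,k)$ whose equator has length $2\pi$. By \cite[Sections~2.3 and~3]{LS}, the equator is unique, the area is $4\pi k$, the poles are at distance $\pi k$, and all other prime geodesics have length $2\pi k$.

Replace an $\varepsilon$-neighbourhood of the first pole, respectively of both poles, by a complete rotationally symmetric cusp of area $o(1)$ whose parallels strictly shrink. This gives a plane, respectively a cylinder. By Clairaut's relation, a closed geodesic that enters a cusp oscillates between two parallels of length $o(1)$ on opposite sides of the equator. So its length is at least $2\pi k-o(1)$. Only the first $k-1$ iterates of the equator are shorter than this. Hence $\rho_k\ge\pi k-o(1)$ as $\varepsilon\to0$.
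\end{proof}

\begin{proof}[Proof of Theorem C]
The group $\Gamma$ is conjugate to a subgroup of $\mathrm O(3)$. It therefore contains a cyclic group of rotations of order $m\ge|\Gamma|/24$. For $m\le2$ we use Croke's inequality. For $m\ge3$ let $M=S^2/\Z_m=S^2(m,m)$ and $k=m$. Normalize as in Section \ref{sec:gen}, so that the sphere has area $m^2/\pi$. It suffices to find a closed geodesic of length at most $m+C$ on the sphere.

If $D>40\lambda$, Proposition \ref{prop:legs} gives a closed geodesic on $M$ whose lift to the sphere is closed. Its length is at most $8\lambda\le8\sqrt{5+2m}\le m+C$.

If $D\le40\lambda$, apply Proposition \ref{prop:sweep} with $j=m$ and with $P_{t_\pm}$ close to the poles. Lift the homotopy to the sphere and contract its two end loops to the poles. The result is a sweepout of degree $\pm1$ by loops of length at most $m-\delta+C\lambda$. By \eqref{eq:lambda} this is at most $m+C$. Birkhoff's minimax theorem now gives the geodesic.
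\end{proof}

\begin{proof}[Proof of Theorem D]
Passing to a double cover, we may assume that the orbifold is orientable. Every conjugacy class of infinite order in $\pi_1^{\mathrm{orb}}$ has a shortest representative, which is a closed geodesic.

If the underlying surface has positive genus, it carries a non-contractible loop of length at most $C\sqrt A$. This is the classical systolic inequality \cite{BZ,He}, applied after smoothing the cone points in small discs. Such a loop has infinite order. Spheres with at most two cone points are covered by Theorem A.

Consider finally a sphere with at least three cone points. Choose conformal coordinates $(t,\theta)$ with two of them at $t=\pm\infty$ and a third at height $0$. By the Cauchy--Schwarz inequality there are parallels of length at most $\sqrt A$ at heights in $(-1,0)$ and $(0,1)$, joined by a vertical segment of length at most $\sqrt{2A}$. We choose all three so that they avoid the cone points. They define loops $x$ and $y$ as in Section \ref{sec:legs}. They also cut the sphere into three discs, each of which contains a cone point.

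If there are at least four cone points, then one of these discs and its complement both contain at least two. Its boundary has infinite order by van Kampen's theorem.

If there are exactly three, then $x$ and $y$ generate a triangle group. If this group is infinite, they act as rotations with distinct centres on the Euclidean or hyperbolic plane, so their commutator has infinite order. If it is finite, it has a cyclic subgroup of index at most $12$. The corresponding cover is a spindle, and Theorem A applies.
\end{proof}

\end{document}
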